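\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hen}{\mathcal{P}}
\newcommand{\Lim}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Periodic Fatou components of generic dissipative H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the periodic Fatou components of generic dissipative complex H\'enon maps, and of all weakly stable ones, with no smallness condition on the Jacobian. For an arbitrary dissipative map, we show that a component outside the classification has lower Lyapunov exponent exactly half the logarithm of the modulus of the Jacobian. Semi-neutral points are handled by a planar argument based on hedgehogs.
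\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A periodic Fatou component of a rational map is an attracting basin, a parabolic basin or a rotation domain. In two variables, the first place to look for an analogue is the family of {\it H\'enon maps}
\begin{equation}\label{eq:henon}
f=h_1\circ\dots\circ h_e,\qquad h_i(z,w)=(P_i(z)-b_iw,\,z),
\end{equation}
where $P_i$ is monic of degree $d_i\geq2$ and $b_i\neq0$. Every polynomial automorphism of $\C^2$ with positive entropy is conjugate to such a map \cite{FM}. The degree of $f$ is $d=\prod d_i$ and its Jacobian is $b=\prod b_i$. All maps in this paper are {\it dissipative}: $|b|<1$.

Let $K^+$ be the set of points with bounded forward orbit. By a {\it Fatou component} we mean a component of $\inte K^+$. An invariant component $\Omega$ is {\it recurrent} if some orbit in $\Omega$ accumulates at a point of $\Omega$. Bedford and Smillie \cite{BS2} (see also \cite{FS}) proved that a recurrent component is
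\begin{itemize}
\item[(I)] the basin of an attracting fixed point, or
\item[(II)] the basin of a disk or annulus on which $f$ is conjugate to an irrational rotation.
\end{itemize}
Lyubich and Peters \cite{LP} proved that if the iterates on a non-recurrent component converge to a point, then the component is
\begin{itemize}
\item[(III)] a component of the basin of a fixed point with multiplier $1$.
\end{itemize}
They also proved that the iterates do converge when $|b|<d^{-2}$, which completes the classification in that range. The bound is needed to apply Wiman's theorem to entire functions of order less than $1/2$. Since then, wandering components \cite{BB} and attracting Herman rings \cite{Kr} have been found. To our knowledge, the classification of periodic components has remained open for $d^{-2}\leq|b|<1$, even for generic maps; see \cite{BT} for a recent account.

In this paper we settle the problem for generic maps and for stable maps, over the whole range $|b|<1$. A component of period $r$ will be called {\it exceptional} if it is not of type (I), (II) or (III) for $f^r$. Fix $d_1,\dots,d_e$ and let $\Hen$ be the space of dissipative maps \eqref{eq:henon}. A periodic point of such a map is attracting, a saddle, or {\it semi-neutral}, meaning that one multiplier has modulus $1$. It is {\it semi-parabolic} if this multiplier is a root of unity. Following Dujardin and Lyubich \cite{DL}, a map is {\it weakly stable} if it has a neighborhood in $\Hen$ in which no periodic orbit changes type.

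\begin{thmx}\label{thm:generic}
The maps with an exceptional component form a meager subset of $\Hen$, and none of them is weakly stable.

Moreover, if $|\lambda|=1$ and $\lambda$ is not a root of unity, then the quadratic map $(z^2+(\lambda+\mu)z-\lambda\mu w,\,z)$, which has a fixed point with multipliers $\lambda$ and $\mu$, has no exceptional component for $\mu$ in a residual subset of the punctured unit disk.
\end{thmx}

This rests on a result that holds for every dissipative map. A {\it limit map} of $\Omega$ is a locally uniform limit on $\Omega$ of iterates $f^{n_j}$, with $n_j\to\infty$.

\begin{thmx}\label{thm:exponent}
Let $\Omega$ be an invariant exceptional component of a dissipative H\'enon map $f$.
\begin{itemize}
\item[a)] $\Omega$ has constant limit maps. Each of them is a saddle fixed point or a fixed point with multiplier $1$.
\item[b)] For every $x\in\Omega$,
\[
\liminf_{n\to\infty}\frac1n\log\|Df^n(x)\|=\frac12\log|b| .
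\]
The corresponding $\limsup$ is $0$ outside a proper analytic subset of $\Omega$.
\end{itemize}
\end{thmx}

Since $\|Df^n\|^2\geq|b|^n$, the value in b) is the smallest one possible. The next theorem shows that such an equality forces a relation between multipliers as soon as the component survives perturbation. Given a holomorphic family $(f_\zeta)$ in $\Hen$, we say that a Fatou component of $f_{\zeta_0}$ is {\it persistent} if it contains a ball which lies in $K^+(f_\zeta)$ for all $\zeta$ near $\zeta_0$.

\begin{thmx}\label{thm:family}
Suppose that $f_{\zeta_0}$ has a persistent exceptional component and no semi-parabolic cycle. Then $f_{\zeta_0}$ has a saddle cycle whose unstable multiplier $u(\zeta)$ satisfies $|b(\zeta)|\,|u(\zeta)|^{\alpha}=1$ for all $\zeta$ near $\zeta_0$, for some constant $\alpha>0$.
\end{thmx}

We do not obtain the classification for every dissipative map. Our results leave open whether the meager set of Theorem \ref{thm:generic} is empty.

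The orbit of an exceptional component alternates between the vicinity of holomorphic curves and long passages near fixed points. To control the passages we use the idea of Firsova, Lyubich, Radu and Tanase \cite{FLRT} that plane topology in a non-analytic center manifold can replace one-variable complex analysis, together with the hedgehogs that they construct in this way. This excludes all semi-neutral points with multiplier different from $1$ (Section \ref{sec:hedgehog}). The argument is a variant of the classical snail lemma \cite{Mi}; related statements appear in \cite{LP} and \cite{LRT}. The remaining passages are described in Section \ref{sec:passages}. In Section \ref{sec:thick} we bound from below the thickness of $\Omega$ around an orbit. If b) failed, $\Omega$ would be thick enough to contain one of its own limit points.

The use of limit maps follows \cite{BS2,LP}. The ratio $|b|^n/\|Df^n\|^2$, which governs the thickness, is familiar from real surface dynamics \cite{BC,HL,PRH}. The invariant in Theorem \ref{thm:family} is analogous to Palis' modulus of a saddle connection \cite{Pa}.

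\section{Limit maps and hedgehogs}\label{sec:hedgehog}

We use the following standard facts \cite{FM,BS1}. Each iterate of $f$ has finitely many fixed points. The forward orbit of a bounded subset of $K^+$ is bounded, locally uniformly in $f$. The Green function $G^+\geq0$ vanishes exactly on $K^+$, is pluriharmonic off $J^+=\partial K^+$, and satisfies $G^+\circ f=d\,G^+$. It is continuous and plurisubharmonic jointly in the point and the map. We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ if also $B\lesssim A$.

In Sections \ref{sec:hedgehog}--\ref{sec:thick}, $\Omega$ is an invariant exceptional component. Fix $x_0\in\Omega$ and a smoothly bounded domain $D\Subset\Omega$ containing $x_0$ and $f(x_0)$. The set $\Lim$ of limit maps is compact and invariant under $h\mapsto f^{\pm1}\circ h$. Every $h\in\Lim$ commutes with $f$, so the constant limit maps are fixed points.

Since $\Omega$ is not recurrent,
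\begin{equation}\label{eq:nonrec}
h(\Omega)\cap\inte K^+=\emptyset\qquad\text{for all }h\in\Lim .
\end{equation}
Indeed, a Fatou component containing $h(x)$ contains some $f^n(x)$, so it equals $\Omega$. In particular no constant limit map is an attracting point. Moreover, $\Lim$ contains a non-constant map. Otherwise, since $f^n(D)$ meets $f^{n+1}(D)$ and the fixed points are finite in number, the iterates would converge to a single point and $\Omega$ would be of type (III).

Let $p$ be a fixed point with multipliers $\lambda$ and $\mu$, where $|\mu|<|\lambda|=1$. We recall the center manifold theory at $p$ (see \cite{HPS} and \cite[\S2]{FLRT}). Take affine coordinates $(\xi,y)$ centered at $p$ in which $Df_p=\operatorname{diag}(\lambda,\mu)$. There is a diffeomorphism $\tilde f$ of $\C^2$, equal to $f$ on a ball $B'$ around $p$, with an invariant $C^1$ graph $W^c$ over the $\xi$-axis, such that:
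\begin{itemize}
\item every point whose backward orbit stays in $B'$ belongs to $W^c$;
\item there is a continuous retraction $\pi:\C^2\to W^c$, along strong stable leaves, with $|\tilde f^n(x)-\tilde f^n(\pi x)|\lesssim|x-\pi x|$ for all $n\geq0$.
\end{itemize}
The graph is tangent to the $\xi$-axis at $p$, and we identify it with $\C$ by means of $\xi$. If a non-constant holomorphic map takes its values in $W^c$, then its $\xi$-coordinate is non-constant, so its image is open in $W^c$.

\begin{thm}[{\cite[Theorem A]{FLRT}}]\label{thm:FLRT}
For every sufficiently small ball $B$ centered at $p$ there is a compact connected set $\mathcal H\subset\overline B\cap W^c$ with $f(\mathcal H)=\mathcal H$, $p\in\mathcal H$ and $\mathcal H\cap\partial B\neq\emptyset$.
\end{thm}

Every neighborhood of $p$ in $W^c$ contains such a hedgehog. Therefore
\begin{equation}\label{eq:noshrink}
\tilde f^{-n}\text{ does not converge uniformly to }p\text{ on any neighborhood of }p\text{ in }W^c .
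\end{equation}

\begin{lemma}\label{lem:trap}
Let $p$ be a saddle or semi-neutral fixed point and $U$ a small neighborhood of $p$. If $h\in\Lim$ and $f^k(h(D))\subset\overline U$ for all $k\in\Z$, then $h\equiv p$.
\end{lemma}

\begin{proof}
This is clear for a saddle. In the semi-neutral case take $\overline U\subset B'$ containing no other fixed point, and suppose that $h$ is not constant. Then $h(D)$ is an open subset of $W^c$. For $x$ close to $h(x_0)$ we have $\pi x\in h(D)$, so the forward $\tilde f$-orbit of $x$ stays in $B'$. It is then a bounded orbit of $f$. Hence $h(x_0)\in\inte K^+$, contrary to \eqref{eq:nonrec}.
\end{proof}

\begin{prop}\label{prop:snail}
Let $p$ be semi-neutral. Suppose that $h\in\Lim$ is non-constant and $f^{-n}\circ h\to p$ locally uniformly on $\Omega$. Then $p\notin h(\Omega)$ and $\lambda=1$.
\end{prop}

\begin{proof}
Let $D'\Subset\Omega$ be any domain containing $D$. Replacing $h$ by some $f^{-n}\circ h$, we may assume that the backward orbit of $V=h(D')$ stays in $B'$. Then $V$ is a domain in $W^c\simeq\C$ on which $f^{-n}\to p$ uniformly. By \eqref{eq:noshrink}, $p\notin V$. As $D'$ is arbitrary, $p\notin h(\Omega)$.

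The maps $\phi_n=f^{-n}|_V:V\to\C\setminus\{0\}$ are continuous and injective. They are holomorphic, because $\phi_n\circ\xi\circ h$ is holomorphic. Also $\phi_{n+1}/\phi_n\to\lambda^{-1}$ uniformly on $V$. Put $z_0=h(f(x_0))$ and $z_n=\phi_n(z_0)$, so that $z_1=h(x_0)\in V$.

Suppose that $\lambda\neq1$. By Koebe's theorem the functions $\phi_n/z_n$ form a normal family. Every limit takes the value $1$ at $z_0$ and $\lambda^{-1}$ at $z_1$, so it is not constant. Hence there is $\varepsilon\in(0,1)$ such that, for large $n$, $\phi_n(V)$ contains the disk $\Delta_n$ of center $z_n$ and radius $\varepsilon|z_n|$.

Join $z_0$ to $z_1$ by a path $\sigma\subset V$, and let $\vartheta_n$ be the variation of the argument along $\phi_n(\sigma)$. Then $\vartheta_{n+1}-\vartheta_n\to0$ and $e^{i\vartheta_n}\to\lambda^{-1}$, so $\vartheta_n$ tends to some $\vartheta\neq0$. Choose $k$ with $|k\vartheta|>\pi$ and $|\lambda^{-k}-1|<\varepsilon$. For large $n$, the paths $\phi_n(\sigma),\dots,\phi_{n+k-1}(\sigma)$ lead from $z_n$ to $z_{n+k}\in\Delta_n$. Closing them by a segment in $\Delta_n$ gives a loop $\ell$ with non-zero winding number about $0$.

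The backward iterates of $\ell$ tend uniformly to $0$. Since $\tilde f$ is a homeomorphism of the plane $W^c$, the same is true of the bounded component of $W^c\setminus\ell$ containing $0$. This contradicts \eqref{eq:noshrink}.
\end{proof}

\section{Passages near a fixed point}\label{sec:passages}

Set
\[
\gamma_n=\sup_D\|Df^n\|,\qquad q_n=\frac{|b|^n}{\gamma_n^2}.
\]
Then $\gamma_n\lesssim1$, $\gamma_{n+1}\asymp\gamma_n$ and $q_n\leq1$.

Choose small disjoint open neighborhoods $U_p$ of the constant limit maps $p$, as in Lemma \ref{lem:trap}. We call a time $n$ {\it free} if $f^n(\overline D)$ is not contained in any $U_p$. Limits along free times are non-constant, so $\gamma_n\asymp1$ for free $n$. Consecutive non-free times belong to the same $p$, because $f^n(D)$ meets $f^{n+1}(D)$. There are infinitely many free times, since otherwise Lemma \ref{lem:trap} would make every limit map constant.

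A {\it passage at $p$} is a pair $N<N'$ of consecutive free times with $f^n(\overline D)\subset U_p$ for $N<n<N'$. If $f^{n_j}\to p$, then the times $n_j$ lie in passages at $p$, and their distance to both ends tends to infinity.

\begin{prop}\label{prop:passage}
Consider a sequence of passages $(N,N')$ at $p$ with $N'-N\to\infty$, and a domain $D'$ with $D\Subset D'\Subset\Omega$. Then $p$ is a saddle or has multiplier $1$. Along a subsequence, and for a fixed $k$, the following holds with $m=N+k$ and $m'=N'-k$.

There is a holomorphic chart $(\xi,\eta)$, whose image is the product of a plane domain and a disk about $0$, and whose derivative and inverse derivative are bounded. It contains $f^n(D')$ for $m\leq n\leq m'$, as well as the limit of $f^{m'}(D')$. There are positive numbers $a_n,c_n$, with $a_m=c_{m'}=1$, such that for $m\leq n\leq m'$:
\begin{itemize}
\item[a)] $|\eta\circ f^n|\lesssim a_n$ and $|\xi\circ f^n-\xi\circ f^n(x_0)|\lesssim c_n$ on $D'$;
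\item[b)] $\gamma_n\gtrsim\max(a_n,c_n)$;
\item[c)] $c_n$ increases and $a_n$ decreases by a definite factor at each step;
\item[d)] $a_nc_n\asymp|b|^n/\Pi$, where $\Pi=|b|^m/c_m$.
\end{itemize}
The constants do not depend on the passage or on $n$. If $p$ is a saddle with unstable multiplier $u$, then $\Pi=|b|^m|u|^{m'-m}$.
\end{prop}

\begin{proof}
Pass to a subsequence so that $f^N\to h^-$ and $f^{N'}\to h^+$. Both limits are non-constant. By Lemma \ref{lem:trap}, $f^n\to p$ locally uniformly whenever $n-N$ and $N'-n$ both tend to infinity. Hence, for $k$ large, the sets $f^n(\overline{D'})$ with $m\leq n\leq m'$ lie in any prescribed neighborhood of $p$. Also $f^i\circ h^-\to p$ and $f^{-i}\circ h^+\to p$ as $i\to+\infty$. If $p$ is semi-neutral, Proposition \ref{prop:snail} gives $\lambda=1$ and $p\notin h^+(\Omega)$.

We write $\xi_n=\xi\circ f^n$, and similarly for other coordinates.

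\smallskip
\noindent{\it Saddle case.} Straighten the local stable and unstable manifolds, so that
\[
\xi_1=u\xi\,(1+O(|\xi|+|\eta|)),\qquad \eta_1=s\eta\,(1+O(|\xi|+|\eta|)),\qquad us=b .
\]
The sum of $|\xi_n|+|\eta_n|$ along an orbit segment near $p$ is uniformly bounded. With $a_n=|s|^{n-m}$ and $c_n=|u|^{n-m'}$ we get
\begin{equation}\label{eq:saddle}
|\eta_n|\asymp a_n|\eta_m|,\qquad |\xi_n|\asymp c_n|\xi_{m'}|
\end{equation}
pointwise on $D'$. This gives a), c) and d).

Since $\xi_m\to0$ and $h^-$ is not constant, the limit of $\eta_m$ is not identically zero. Fix a point $x$ with $x,f(x)\in D$ at which this limit does not vanish. Then
\begin{equation}\label{eq:lower}
\gamma_n\gtrsim|\eta_n(f(x))-\eta_n(x)|=|\eta_{n+1}(x)-\eta_n(x)|\gtrsim|\eta_n(x)|\gtrsim a_n .
\end{equation}
The same argument with $\xi$ and $h^+$ gives $\gamma_n\gtrsim c_n$.

\smallskip
\noindent{\it Case of multiplier $1$.} By Ueda \cite{U1,U2} and Hakim \cite{Ha} (see also \cite[\S3]{FLRT} and \cite[Theorem F]{LRT}), there are local coordinates and an integer $\nu\geq1$ with
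\[
\xi_1=\xi+\xi^{\nu+1}+O(\xi^{\nu+2}),\qquad y_1=by+\xi\,g(\xi,y).
\]
Put $X=-1/(\nu\xi^\nu)$. Over each of the $\nu$ components of $\{\operatorname{Re}X<-R_0\}$ there is a repelling petal. It is a backward invariant holomorphic graph $y=\psi(\xi)$ contained in the center manifold, so $\psi'$ is bounded and $\psi(\xi)\to0$ as $\xi\to0$. With $\eta=y-\psi(\xi)$ the map takes the form
\[
X_1=X+1+E(X,\eta),\qquad \eta_1=\kappa(X,\eta)\,\eta,\qquad E,\ \kappa-b=O(|X|^{-1/\nu}).
\]
We work over the convex sector $S=\{|\arg(-X-R)|<\pi/4\}$, with $R$ large and $|\eta|$ small. There, by Cauchy's estimates, the $X$-derivatives of $E$ and $\kappa$ are $O(|X|^{-1-1/\nu})$, and their $\eta$-derivatives are bounded.

The backward orbit of $h^+(\overline{D'})$ tends to $p$ and avoids $p$, so it eventually avoids the local strong stable manifold $\{\xi=0\}$. Along this orbit $X$ changes by nearly $-1$ at each step. Thus, for $k$ large, $X_{m'}(\overline{D'})$ lies in a fixed compact subset of $S$. Going backwards, $f^n(D')$ stays over $S$ and over a single petal for $m\leq n\leq m'$, and
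\[
|X_n|\asymp-\operatorname{Re}X_n\asymp m'-n+1 .
\]
Define $c_n=(m'-n+1)^{-1-1/\nu}$ and $a_n=\prod_{m\leq i<n}|\kappa(f^i(x_0))|$. Then c) holds, and the sums $\sum c_n$ and $\sum|\eta_n|$ are uniformly bounded.

For $x\in D'$, the difference $Y_n=X_n(x)-X_n(x_0)$ satisfies
\[
|Y_{n+1}-Y_n|\lesssim|X_n(x_0)|^{-1-1/\nu}|Y_n|+|\eta_n(x)|+|\eta_n(x_0)| .
\]
Since $Y_{m'}$ is bounded and $R$ is large, Gronwall's inequality shows that $Y_n$ is bounded. It follows that $|\xi_n(x)-\xi_n(x_0)|\lesssim c_n$ and that $\sum|\kappa(f^n(x))-\kappa(f^n(x_0))|$ is bounded. Hence $|\eta_n|\asymp a_n|\eta_m|$ on $D'$, which proves a). Again $\xi_m\to0$, so \eqref{eq:lower} applies. Together with $\gamma_n\gtrsim|\xi_{n+1}(x_0)-\xi_n(x_0)|\asymp c_n$, this proves b).

In the coordinates $(X,\eta)$ the Jacobian of $f$ is $\kappa\,(1+O(|X|^{-1-1/\nu}+|\eta|))$, so that of $f^{n-m}$ at $f^m(x_0)$ has modulus $\asymp a_n$. In the same coordinates the form $dz\wedge dw$ has density of modulus $\asymp|X|^{-1-1/\nu}$. Therefore $a_nc_n\asymp|b|^{n-m}c_m$, which is d).
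\end{proof}

By b) and d), $q_n\lesssim\Pi\min(a_n/c_n,\,c_n/a_n)$ for $m\leq n\leq m'$. By c), for any fixed $\theta>0$,
\begin{equation}\label{eq:peak}
\sum_{N\leq n\leq N'}q_n^{\theta}\lesssim\Pi^{\theta}.
\end{equation}

\begin{lemma}\label{lem:normal}
The maps $(f^n-f^n(x_0))/\gamma_n$ are locally uniformly bounded on $\Omega$, and none of their limits is constant.
\end{lemma}

\begin{proof}
It suffices to bound them on a given compact set, along a subsequence of any sequence for which $f^n\to h\in\Lim$. If $h$ is not constant, then $\gamma_n\asymp1$ and there is nothing to prove. If $h$ is constant, apply parts a) and b) of Proposition \ref{prop:passage} with $D'$ large, and Cauchy's estimates. Finally, every limit $g$ has $\sup_D\|Dg\|=1$.
\end{proof}

\section{The thickness of the component}\label{sec:thick}

We first choose a curve on which no map in the closure of the family of Lemma \ref{lem:normal} is constant. By compactness, these maps vanish at $x_0$ to order at most $l$, for some $l$. Let
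\[
\varphi(t)=x_0+\delta_0\,(t^{l+1},t^{l+2}),\qquad |t|<5,
\]
with $\delta_0$ so small that the image lies in $D$. A function of order at most $l$ at $x_0$ cannot vanish identically along $\varphi$. Indeed, its monomials of lowest degree give distinct powers of $t$, smaller than those given by all its other monomials.

Put $F_n=f^n\circ\varphi$. The maps $F_n'/\gamma_n$ lie in a compact family of non-zero holomorphic maps. Hence there is $k\geq1$ with the following property. For every $n$, one of the two coordinates of $F_n$, which we denote by $A_n$, satisfies
\begin{equation}\label{eq:loj}
|A_n'(t)|\gtrsim\gamma_n\min(1,\dist(t,Z_n))^k,\qquad |t|\leq4,
\end{equation}
where $Z_n$ is a set of at most $k$ points. Also $|F_n'|,|F_n''|\lesssim\gamma_n$ for $|t|\leq4$. Set
\[
\theta=\frac1{6k+2},\qquad Q_N=\Big(\sum_{n\geq N}q_n^{\theta}\Big)^{1/\theta}.
\]

\begin{prop}\label{prop:thick}
There is $r_1>0$ such that, whenever $Q_N<\infty$, the estimate
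\[
\dist(F_N(t),\partial\Omega)\gtrsim\frac{|b|^N}{\gamma_NQ_N}
\]
holds on some disk of radius $r_1$ in $\{|t|<2\}$. The constant is independent of $N$.
\end{prop}

\begin{proof}
Define
\[
\Phi_n(t,w)=F_n(t)+\frac{w}{A_n'(t)}\,e_n ,
\]
where $e_n=(0,1)$ if $A_n$ is the first coordinate, and $e_n=(-1,0)$ if it is the second. The Jacobian of $\Phi_n$ is $1$.

\smallskip
\noindent{\it Step 1: one iterate.} Let $0<\rho\leq1$ and $|t|<3$, and suppose that $t$ is at distance more than $\rho$ from $Z_n\cup Z_{n+1}$. By \eqref{eq:loj} and the bound on second derivatives, $A_{n+1}$ is univalent on a disk about $t$ of radius $\asymp\rho^k$, and the image contains a disk about $A_{n+1}(t)$ of radius $\asymp\gamma_n\rho^{2k}$. For $|w|\lesssim\gamma_n^2\rho^{3k}$ we have
\[
|f(\Phi_n(t,w))-F_{n+1}(t)|\lesssim\frac{|w|}{\gamma_n\rho^k}.
\]
So there is a small uniform $c_0>0$ such that, for $|w|<R:=c_0\gamma_n^2\rho^{3k}$, we can solve
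\[
f(\Phi_n(t,w))=\Phi_{n+1}(t',w'),\qquad |t'-t|\leq1,\quad |w'|\lesssim\gamma_n^2,
\]
holomorphically in $(t,w)$. The map $(t,w)\mapsto(t',w')$ fixes $\{w=0\}$ pointwise and has Jacobian $b$, so $\partial w'/\partial w=b$ on $\{w=0\}$. The Schwarz lemma in $w$ gives
\begin{equation}\label{eq:step}
|t'-t|\lesssim\frac{|w|}{\gamma_n^2\rho^{3k}},\qquad |w'-bw|\lesssim\frac{|w|^2}{\gamma_n^2\rho^{6k}} .
\end{equation}

\noindent{\it Step 2: all iterates.} Fix $r_0>0$ such that $\{|t|<2\}$ contains $k+1$ disjoint disks of radius $3r_0$. One of them, centered at $t_*$, misses $Z_N$. Put $\delta=r_0/(20k)$ and, for $n\geq N$,
\[
\rho_n=\delta\,(q_n/Q_N)^\theta,\qquad W=c_1|b|^N/Q_N,\qquad \varepsilon_n=W|b|^{-N}q_n\,\rho_n^{-6k},
\]
where $c_1>0$ is a small constant. By the choice of $\theta$,
\begin{equation}\label{eq:sums}
\sum_{n\geq N}\rho_n=\delta,\qquad \sum_{n\geq N}\varepsilon_n/\rho_n=c_1\delta^{-6k-1}.
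\end{equation}
At time $n$ use the rescaled coordinate $v$ given by $w=Wb^{n-N}v$. If $c_1$ is small, Step 1 applies with $\rho=\rho_n$ for $|v|<4$. By \eqref{eq:step}, the $n$-th step then has the form $\mathrm{id}+E_n$ in the coordinates $(t,v)$, where $E_n$ is holomorphic and $|E_n|\lesssim\varepsilon_n$.

Multiply $E_n$ by a cut-off function with Lipschitz constant $\lesssim1/\rho_n$, equal to $1$ on
\[
\{|t|\leq5/2,\ |v|\leq2,\ \dist(t,Z_n\cup Z_{n+1})\geq3\rho_n\}
\]
and supported in $\{|t|\leq11/4,\ |v|\leq3,\ \dist(t,Z_n\cup Z_{n+1})\geq2\rho_n\}$. By Cauchy's estimates, we obtain a map $T_n$ of $\C^2$ such that the supremum and the Lipschitz constant of $T_n-\mathrm{id}$ are $\lesssim\varepsilon_n/\rho_n$. Write $(t_n,v_n)=T_{n-1}\circ\dots\circ T_N(t,v)$. By \eqref{eq:sums}, for $c_1$ small all these compositions differ from the identity by maps whose supremum and Lipschitz constant are at most $1/4$.

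Fix $v$ with $|v|<1$. The map $t\mapsto t_n$ multiplies distances by at least $3/4$. Hence the set of $t$ for which $t_n$ is within $3\rho_n$ of $Z_n\cup Z_{n+1}$ is covered by $2k$ sets of diameter at most $8\rho_n$. The sum of these diameters over all $n\geq N$ is at most $16k\delta<r_0$. So there is a circle $|t-t_*|=r$, with $r_0<r<2r_0$, that avoids all of them.

For $t$ on this circle every cut-off equals $1$ along the orbit. Thus
\[
f^{n-N}(\Phi_N(t,Wv))=\Phi_n(t_n,Wb^{n-N}v_n),
\]
which is within $O(\gamma_n)$ of $F_n(t_n)$ and so is bounded. The subharmonic function $t\mapsto G^+(\Phi_N(t,Wv))$ therefore vanishes on the circle, and hence inside it.

\smallskip
\noindent{\it Step 3: conclusion.} The image under $\Phi_N$ of $\{|t-t_*|<r_0,\ |w|<W\}$ is an open connected subset of $K^+$ that meets $\Omega$, so it lies in $\Omega$. On this disk $|A_N'|\asymp\gamma_N$. Moreover $W\leq c_1\gamma_N^2$, because $Q_N\geq q_N$. Inverting $A_N$ as in Step 1, we see that the image contains a ball of radius $\asymp W/\gamma_N$ about $F_N(t)$ whenever $|t-t_*|<r_0/2$.
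\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
We first prove that
\begin{equation}\label{eq:main}
\limsup_{n\to\infty}\frac1n\log q_n=0 .
\end{equation}
Since $q_n\leq1$, if this fails then $Q_N$ is finite and tends to $0$ exponentially fast. We assume this and establish two claims.

\smallskip
\noindent{\it Claim 1: $Q_N/q_N\to\infty$ along free times.} At free times $\gamma_N\asymp1$. If $Q_N\lesssim q_N$ along a sequence of free times, Proposition \ref{prop:thick} gives points $F_N(t)$, with $|t|<2$, at a definite distance from $\partial\Omega$. An accumulation point lies in $\Omega$ and is a value of a limit map. This contradicts \eqref{eq:nonrec}.

As a consequence, $Q_{N'}/Q_N\to1$ along consecutive free times $N<N'$ with $N'-N$ bounded.

\smallskip
\noindent{\it Claim 2: there is $c>0$ with $Q_{N'}\geq cQ_N$ for all consecutive free times $N<N'$.} Otherwise $Q_{N'}/Q_N\to0$ along a sequence of passages at some $p$, and $N'-N\to\infty$ by Claim 1. Apply Proposition \ref{prop:passage}. By \eqref{eq:peak} we have $Q_N\lesssim\Pi+Q_{N'}$. Also $Q_{m'}\lesssim Q_{N'}$, since $N'-m'$ is fixed. Hence $Q_{m'}/\Pi\to0$.

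Along a subsequence, the disks given by Proposition \ref{prop:thick} at time $m'$ contain a fixed disk $\Delta$. For $t\in\Delta$, parts a) and d) of Proposition \ref{prop:passage} give
\[
|\eta(F_{m'}(t))|\lesssim a_{m'}\asymp\frac{|b|^{m'}}{\Pi},
\qquad\text{while}\qquad
\dist(F_{m'}(t),\partial\Omega)\gtrsim\frac{|b|^{m'}}{Q_{m'}} .
\]
So, far enough along the sequence, the point with coordinates $(\xi(F_{m'}(t)),0)$ belongs to $\Omega$ for every $t\in\Delta$.

Let $h=\lim f^{m'}$. It is non-constant, and $\eta\circ h=0$ on $D$ because $a_{m'}\to0$. By the choice of $\varphi$, the function $\xi\circ h\circ\varphi$ is non-constant. Fix $t_0\in\Delta$. By Hurwitz's theorem, the value $\xi(h(\varphi(t_0)))$ is eventually attained by $\xi\circ F_{m'}$ on $\Delta$. Hence $h(\varphi(t_0))\in\Omega$, contrary to \eqref{eq:nonrec}. This proves Claim 2.

\smallskip
Given $\varepsilon>0$, we now have $Q_{N'}\geq e^{-\varepsilon(N'-N)}Q_N$ for all large consecutive free times. Indeed, this follows from Claim 2 when $N'-N\geq\varepsilon^{-1}\log(1/c)$, and from Claim 1 otherwise. Thus $Q_N\gtrsim e^{-\varepsilon N}$ along free times, for every $\varepsilon>0$. This contradicts the exponential decay and proves \eqref{eq:main}.

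Equation \eqref{eq:main} says that $\liminf\frac1n\log\gamma_n=\frac12\log|b|$. By Lemma \ref{lem:normal}, $|b|^{n/2}\leq\|Df^n(x)\|\lesssim\gamma_n$ for each $x\in\Omega$, which gives the first assertion of b). The second holds wherever the derivative of a fixed non-constant limit map does not vanish. Finally, $\gamma_n\to0$ along a subsequence, so there is a constant limit map. Proposition \ref{prop:passage} gives the rest of a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Passing to an iterate, we may assume that the component $\Omega$ is invariant under $f=f_{\zeta_0}$. Take for $x_0$ the center of a ball $B$ that lies in $K^+(f_\zeta)$ for all $\zeta$ near $\zeta_0$. The maps $(\zeta,x)\mapsto f_\zeta^n(x)$ are uniformly bounded, hence equicontinuous, near $(\zeta_0,x_0)$.

By hypothesis and Theorem \ref{thm:exponent}, the constant limit maps are saddles. Choose each $U_p$ so small that, for all $\zeta$ near $\zeta_0$, the saddle chart of $f_\zeta$ used for \eqref{eq:saddle} covers a fixed neighborhood of $\overline{U_p}$.

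By \eqref{eq:main} there are times $n\to\infty$ with $q_n=e^{-o(n)}$. Along them $\gamma_n\to0$, so we may assume that they lie in passages at one saddle $p$, with lengths tending to infinity. Let $m,m'$ be as in Proposition \ref{prop:passage} and put $M=m'-m$. By \eqref{eq:peak},
\begin{equation}\label{eq:below}
|b(\zeta_0)|^m|u(\zeta_0)|^M=\Pi\geq e^{-o(m+M)} .
\end{equation}

By equicontinuity there is a neighborhood of $(\zeta_0,x_0)$, independent of the passage, on which $f_\zeta^n(x)$ stays in the saddle chart for $m\leq n\leq m'$. On this neighborhood \eqref{eq:saddle} gives $|\xi_\zeta(f^m_\zeta(x))|\lesssim|u(\zeta)|^{-M}$, and the other coordinate is bounded. Cauchy's estimates in $x$ yield
\begin{equation}\label{eq:above}
|b(\zeta)|^m=|\det Df_\zeta^m(x_0)|\lesssim|u(\zeta)|^{-M}.
\end{equation}
In particular $M/m$ is bounded, and we may assume that $M/m\to\alpha$. The pluriharmonic function $\log|b|+\alpha\log|u|$ is non-positive near $\zeta_0$ by \eqref{eq:above}, and non-negative at $\zeta_0$ by \eqref{eq:below}. So it vanishes identically near $\zeta_0$. Since $|b|<1$, we have $\alpha>0$.
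\end{proof}

Two lemmas allow us to check the hypotheses of Theorem \ref{thm:family}.

\begin{lemma}\label{lem:trace}
Let $f_\zeta$ be obtained from $f\in\Hen$ by adding $\zeta\in\C$ to every $P_i$. Given $r\geq1$ and $\tau\in\C$, there are only finitely many $\zeta$ for which $f_\zeta^r$ has a fixed point where its derivative has trace $\tau$.
\end{lemma}

\begin{proof}
The set of such $\zeta$ is constructible, so it suffices to show that it is bounded. After relabeling the factors, a fixed point of $f^r_\zeta$ is a periodic sequence with $z_{j+1}=P_j(z_j)+\zeta-b_jz_{j-1}$. Looking at the largest term gives $\max|z_j|=O(|\zeta|^{1/2})$ as $\zeta\to\infty$. Hence $P_j(z_j)\sim-\zeta$, and $P_j'(z_j)\to\infty$ for every $j$. The trace is then asymptotic to $\prod P_j'(z_j)$, which tends to infinity.
\end{proof}

\begin{lemma}\label{lem:persist}
Every periodic Fatou component of a weakly stable map is persistent in $\Hen$.
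\end{lemma}

\begin{proof}
Passing to an iterate, assume that the component $\Omega$ of $f_{\zeta_0}$ is invariant, and take $x_0$ and $D$ as before. Dujardin and Lyubich \cite{DL} proved that $J^+$ moves continuously in the Hausdorff topology in a weakly stable dissipative family. So $D$ misses $J^+(f_\zeta)$ for $\zeta$ near $\zeta_0$, and the plurisubharmonic function $G(\zeta,x)=G^+_{f_\zeta}(x)$ is pluriharmonic in $x\in D$.

The complex Hessian of $G$ is a positive matrix of measures whose $x$-block is zero. Its mixed entries therefore vanish too, so $\partial_xG$ is holomorphic in $(\zeta,x)$. For $x$ near $x_0$,
\[
(d-1)\,G(\zeta,x)=G(\zeta,f_\zeta(x))-G(\zeta,x)=2\operatorname{Re}\int_x^{f_\zeta(x)}\partial_xG
\]
is then pluriharmonic in $\zeta$. It is non-negative and vanishes at $\zeta_0$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For each ball $B$ with rational center and radius, the set of maps with $B\subset K^+$ is closed, so its boundary is nowhere dense. Outside the union of these boundaries, every Fatou component is persistent.

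On the lines of Lemma \ref{lem:trace} the Jacobian is constant, so a multiplier determines the trace. It follows that, for each $r$, the closed set of maps for which $f^r$ has a fixed point with multiplier $1$ has empty interior. It also follows that the relation of Theorem \ref{thm:family} cannot hold on an open subset of $\Hen$, since it would make $u$ locally constant along such a line. By Theorem \ref{thm:family}, the maps with an exceptional component form a meager set.

A weakly stable map has no semi-parabolic cycle. Otherwise some iterate would have a fixed point with multiplier $1$. The fixed points near it would stay semi-neutral for nearby maps, and their neutral multiplier, being holomorphic of modulus one, would stay equal to $1$. We have just excluded this. By Lemma \ref{lem:persist} and Theorem \ref{thm:family}, a weakly stable map has no exceptional component.

For the quadratic family, the same Baire argument gives persistence for a residual set of $\mu$. As $\mu\to0$, the cycles of a given period remain bounded and converge to cycles of $z^2+\lambda z$, and their traces converge to the multipliers of those cycles. The relation of Theorem \ref{thm:family} would persist under analytic continuation of the algebraic function $u(\mu)$. It would force $u\to\infty$ as $\mu\to0$, which is impossible.

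Finally, for each $r$, the set of $\mu$ for which $f^r$ has a fixed point with multiplier $1$ is finite or cofinite. If it were cofinite, $z^2+\lambda z$ would have a parabolic cycle in addition to its neutral fixed point $0$. But a quadratic polynomial has at most one non-repelling cycle in $\C$ \cite{Sh}. So only countably many $\mu$ give a semi-parabolic cycle, and Theorem \ref{thm:family} completes the proof.
\end{proof}

\begin{thebibliography}{FLRT}

\bibitem[BB]{BB} P. Berger, S. Biebler, {\it Emergence of wandering stable components}, J. Amer. Math. Soc. 36 (2023).

\bibitem[BC]{BC} M. Benedicks, L. Carleson, {\it The dynamics of the H\'enon map}, Ann. of Math. 133 (1991), 73--169.

\bibitem[BS1]{BS1} E. Bedford, J. Smillie, {\it Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

\bibitem[BS2]{BS2} E. Bedford, J. Smillie, {\it Polynomial diffeomorphisms of $\C^2$. II: Stable manifolds and recurrence}, J. Amer. Math. Soc. 4 (1991), 657--679.

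\bibitem[BT]{BT} L. Boc Thaler, {\it On the rank-one limit sets for maps in the constant-Jacobian shear group of $\C^2$}, arXiv:2610.17335.

\bibitem[DL]{DL} R. Dujardin, M. Lyubich, {\it Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$}, Invent. Math. 200 (2015), 439--511.

\bibitem[FLRT]{FLRT} T. Firsova, M. Lyubich, R. Radu, R. Tanase, {\it Hedgehogs for neutral dissipative germs of holomorphic diffeomorphisms of $(\C^2,0)$}, arXiv:1611.09342.

\bibitem[FM]{FM} S. Friedland, J. Milnor, {\it Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem[FS]{FS} J. E. Forn\ae ss, N. Sibony, {\it Classification of recurrent domains for some holomorphic maps}, Math. Ann. 301 (1995), 813--820.

\bibitem[Ha]{Ha} M. Hakim, {\it Attracting domains for semi-attractive transformations of $\C^p$}, Publ. Mat. 38 (1994), 479--499.

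\bibitem[HL]{HL} M. Holland, S. Luzzatto, {\it Stable manifolds under very weak hyperbolicity conditions}, J. Differential Equations 221 (2006).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, {\it Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Kr]{Kr} R. Krikorian, {\it Exotic rotation domains and Herman rings for quadratic H\'enon maps}, preprint.

\bibitem[LP]{LP} M. Lyubich, H. Peters, {\it Classification of invariant Fatou components for dissipative H\'enon maps}, Geom. Funct. Anal. 24 (2014), 887--915.

\bibitem[LRT]{LRT} M. Lyubich, R. Radu, R. Tanase, {\it Hedgehogs in higher dimensions and their applications}, arXiv:1611.09840.

\bibitem[Mi]{Mi} J. Milnor, {\it Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem[Pa]{Pa} J. Palis, {\it A differentiable invariant of topological conjugacies and moduli of stability}, Ast\'erisque 51 (1978), 335--346.

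\bibitem[PRH]{PRH} E. Pujals, F. Rodriguez Hertz, {\it Critical points for surface diffeomorphisms}, J. Mod. Dyn. 1 (2007), 615--648.

\bibitem[Sh]{Sh} M. Shishikura, {\it On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 1--29.

\bibitem[U1]{U1} T. Ueda, {\it Local structure of analytic transformations of two complex variables I}, J. Math. Kyoto Univ. 26 (1986), 233--261.

\bibitem[U2]{U2} T. Ueda, {\it Local structure of analytic transformations of two complex variables II}, J. Math. Kyoto Univ. 31 (1991), 695--711.

\end{thebibliography}
\end{document}
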